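\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{rem}[df]{Remark}
\newtheorem{ex}[df]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{thm}[df]{Theorem}
\newtheorem{cor}[df]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cone}{\mathcal C}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{center}
\LARGE Holomorphic Rigidity of Affine Surfaces of Type $E_6$, $E_7$ and $E_8$
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
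\end{center}

\bigskip
{\small\noindent ABSTRACT. The smooth fibers of the semiuniversal deformation of a Du Val singularity form a family of diffeomorphic affine surfaces. We show that in the types $E_6$, $E_7$ and $E_8$ every biholomorphic map between two such surfaces is algebraic, and even diagonal in the usual coordinates. No growth condition is imposed. Consequently the periods of these surfaces are biholomorphic invariants, and their holomorphic automorphism groups are finite. In the types $A$ and $D$ transcendental automorphisms always exist. The proof recovers the degree of a polynomial from the K\"ahler--Einstein metrics of bounded subdomains.}

\tableofcontents

\section{Introduction}

Let $\Gamma\subset SU(2)$ be a non-trivial finite group. The smooth fibers of the semiuniversal deformation of the affine cone $\C^2/\Gamma$ will be called \emph{affine surfaces of type} $A_n$, $D_n$ or $E_n$, according to the type of $\Gamma$. By Kronheimer \cite{Kr}, they are the complex surfaces which underlie the asymptotically locally Euclidean (ALE) hyperk\"ahler $4$-manifolds in a general complex structure. Surfaces of the same type are diffeomorphic. Each carries an algebraic volume form $\Omega$, whose periods vary in the family.

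This article concerns the following problem. \emph{Does the complex manifold alone determine the algebraic structure and the periods?} For affine varieties of log general type, biholomorphic maps are algebraic by a theorem of Sakai \cite{Sa}. Our surfaces lie at the other extreme, since their logarithmic Kodaira dimension is $-\infty$. In this range biholomorphic surfaces need not be isomorphic \cite{FM}, and holomorphic automorphism groups can be enormous. For instance, the surfaces of type $A$ have the density property \cite{KK}. The periods give no immediate help, because a biholomorphic map may multiply $\Omega$ by a non-constant holomorphic unit.

The closest results known to us concern algebraic objects. The algebraic automorphisms of the cones $\C^2/\Gamma$ are described in \cite{AZ}. The affine surfaces which are quasi-homogeneous under the flows of complete algebraic vector fields are classified in \cite{KKL}. Neither result controls an arbitrary biholomorphic map.

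We solve the problem in the exceptional types. These surfaces are the smooth surfaces
\begin{equation}\label{Normal}
X=\{z^2=y^3+A(x)y+B(x)\}\subset\C^3
\end{equation}
with $A$ and $B$ as in the following table.
\[
\begin{array}{c|l|l|c}
 & A(x) & B(x) & \text{weights of }x,y,z\\ \hline
E_6 & a_2x^2+a_1x+a_0 & x^4+b_2x^2+b_1x+b_0 & 6,\ 8,\ 12\\
E_7 & x^3+a_1x+a_0 & b_4x^4+\dots+b_0 & 8,\ 12,\ 18\\
E_8 & a_3x^3+\dots+a_0 & x^5+b_3x^3+\dots+b_0 & 12,\ 20,\ 30
\end{array}
\]
Our main result is the following (see Theorem \ref{Main} and Corollary \ref{Cor}).

\begin{thm}\label{Intro} Let $X$ and $X'$ be smooth surfaces of the form \eqref{Normal}. Then the following hold:
\begin{itemize}
\item[(1)] Every biholomorphic map $X\to X'$ is the restriction of a diagonal linear map of $\C^3$. In particular, it preserves the algebraic volume forms up to a constant.
\item[(2)] The surfaces of type $E_n$ form an $(n-1)$-dimensional family of biholomorphism classes.
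\item[(3)] The group of holomorphic automorphisms of $X$ is finite. For general $X$ it has order two.
\end{itemize}
\end{thm}

The exceptional types are the only ones in which all holomorphic automorphisms are algebraic (Remark \ref{Sharp}). We do not decide whether the periods are biholomorphic invariants in the types $A$ and $D$.

The idea of the proof is as follows. In the complete K\"ahler--Einstein metric of a large standard domain of $X$, the topology of $X$ is concentrated in a tiny region. This region is surrounded by an almost flat neck modelled on $\C^2/\Gamma$. We enlarge the domain continuously until it becomes a standard domain of $X'$. The resulting variation of the metric is governed by a \emph{positive} solution of a linear elliptic equation. Harnack's inequality then shows that the neck shrinks but keeps its shape. This is an analogue of Loewner's method in one variable. Shrinking metrics were used in a related way for the K\"ahler--Ricci flow by Chau and Tam \cite{CT}. The main difficulty is to exclude collapsing, and this is where the type of $\Gamma$ matters.

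Section 2 collects the facts that we need about the surfaces \eqref{Normal} and about Einstein metrics.

In Section 3 we prove a rigidity theorem for Ricci-flat K\"ahler surfaces with polyhedral symmetry. It assumes nothing about volume growth or curvature decay.

In Section 4 we use it to show that necks persist. Theorem \ref{Intro} is deduced in Section 5.

\section{Preliminaries}

\subsection{The end of an exceptional surface}

We fix a smooth surface $X$ as in \eqref{Normal}. The part of highest weight of its equation defines the cone $\cone=\C^2/\Gamma$, where $\Gamma$ is the binary tetrahedral, octahedral or icosahedral group. The weights are the degrees of the basic invariants of $\Gamma$. We denote the flat metric of $\cone$ by $g_\cone$ and the distance from the vertex by $r$. On $X$ we let $\Omega=dx\wedge dy/z$ and $\mu=\Omega\wedge\bar\Omega$. The form $\Omega$ has neither zeros nor poles.

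The weighted rescalings of $X$ converge smoothly to $\cone$ away from the vertex. Hence there are a compact connected domain $K\subset X$ and a diffeomorphism
\[
X\setminus K\cong\{r>r_0\}\subset\cone
\]
with the following property. After the dilation by $1/R$, the complex structure of $X$, the form $R^{-2}\Omega$ and the rescaled coordinate functions converge to those of $\cone$ as $R\to\infty$, smoothly on compact subsets of $\cone\setminus\{0\}$. We regard $r$ as a function on $X\setminus K$ and fix a point $o\in K$. We may enlarge $K$, so $o$ can be any given point.

The function $r^2$ is strictly plurisubharmonic outside a compact set. Since $X$ is Stein, there is a smooth strictly plurisubharmonic exhaustion $\varrho$ which equals $r^2$ outside a compact set. For some $c>0$ we have
\begin{equation}\label{Rho}
(\ddb\varrho)^2\geq c\mu\quad\text{on }X.
\end{equation}

\noindent\textbf{Notation:} The Laplacian $\Delta$ is non-positive, so $\Delta=2\tr_\omega\ddb$ on a K\"ahler manifold. The letters $c$ and $C$ denote positive constants which may change from line to line.

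\subsection{K\"ahler--Einstein metrics on bounded domains}

\begin{df} A domain $D\subset X$ is \emph{admissible} if it is a connected component of $\{\varrho_1<t_1,\ \varrho_2<t_2\}$, where $\varrho_1,\varrho_2$ are smooth strictly plurisubharmonic exhaustions of $X$.
\end{df}

If $\omega$ is a K\"ahler form with $\Ric\omega=-\omega$, then $\varphi=\log(\omega^2/\mu)$ satisfies
\begin{equation}\label{KE}
\omega=\ddb\varphi,\qquad(\ddb\varphi)^2=e^\varphi\mu.
\end{equation}
The following lemma is essentially due to Cheng, Mok and Yau \cite{CY2}, \cite{MY}. We include a proof because we need continuity at critical values as well.

\begin{lemma}\label{Family} Every admissible domain $D$ carries a unique complete solution $\omega_D=\ddb\varphi_D$ of \eqref{KE}. If $D\subset D'$, then $\varphi_{D'}\leq\varphi_D$ on $D$. For the component containing a given point, $\varphi_D$ depends continuously on $t_1$ in the $C^\infty_{\rm loc}$ topology.
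\end{lemma}

\begin{proof} Uniqueness and monotonicity follow from Yau's Schwarz lemma for volume forms \cite{Ya}, \cite{MY}. On smoothly bounded strictly pseudoconvex domains a complete solution exists, and it tends to $+\infty$ at the boundary \cite{CY2}.

Let $\varphi$ be any complete solution on a subdomain of $\{\varrho_1<t_1,\varrho_2<t_2\}$ which tends to $+\infty$ at the boundary. It satisfies three estimates, uniformly for bounded $t_1,t_2$.

First, $-2\log(t-\varrho_i)-C$ is a subsolution of \eqref{KE} for large $C$. Applying the maximum principle and letting $t$ decrease to $t_i$, we get
\begin{equation}\label{Barrier}
\varphi\geq-2\log(t_i-\varrho_i)-C.
\end{equation}

Second, comparison with coordinate balls bounds $\varphi$ locally from above. The Schwarz lemma \cite{Ya}, applied to the bounded functions $x,y,z$, bounds $\omega$ from below. So $\omega$ is locally uniformly equivalent to a fixed metric, and the usual interior estimates bound all derivatives of $\varphi$.

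Third, choose $C$ such that $w=\varphi+C>2$. Since $\Delta w=4$, the function $w-2s^2$ is positive and harmonic on the product of the domain with $\{|s|<1\}$. The gradient estimate of \cite{CY1} gives $|\nabla\log w|\leq C$.

Now take a sequence of such solutions, with parameters tending to $t_1,t_2$, whose domains eventually contain each compact subset of $D$. A subsequence converges to a solution $\varphi$ on $D$. The function $\log(\varphi+C)$ is Lipschitz, and it is proper by \eqref{Barrier}. Hence the limit is complete. Exhausting $D$ by smooth strictly pseudoconvex domains proves existence. Varying $t_1$ and using uniqueness proves continuity.
\end{proof}

We write $g_D$ and $d_D$ for the metric and the distance of $\omega_D$, and $B(t)$ for the $g_D$-ball of radius $t$ about $o$.

\subsection{Limits of Einstein metrics}

We use the following known results.

\begin{thm}\label{Compact} (\cite{An}, \cite{BKN}, \cite{Ti}, \cite{CN})
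\begin{itemize}
\item[(1)] Consider a sequence of complete pointed K\"ahler--Einstein surfaces whose Einstein constants tend to $0$. Assume that the unit balls about the base points have volume bounded below. Then a subsequence converges to a complete Ricci-flat K\"ahler orbifold with isolated singularities. The convergence is smooth on the regular part, and volumes of balls converge.
\item[(2)] A complete Ricci-flat $4$-manifold with Euclidean volume growth is ALE and has finite fundamental group.
\end{itemize}
\end{thm}

\begin{thm}\label{Instantons} Let $N$ be a complete, non-compact, non-flat hyperk\"ahler $4$-manifold with $\int|\Rm|^2<\infty$.
\begin{itemize}
\item[(1)] (\cite{SZ}, Theorem 1.2) $N$ is of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$.
\item[(2)] (\cite{Kr}) If $N$ is ALE, it contains a sphere of self-intersection $-2$.
\end{itemize}
\end{thm}

The first two types have volume growth of order $4$ and $3$. In the other four types, $N$ is the interior of a compact manifold whose boundary is a $2$-torus bundle over the circle.

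\begin{rem}\label{Holonomy} Suppose that a flat unitary line bundle is topologically trivial on every relatively compact open set. On such a set its connection is given by a closed $1$-form. Hence its holonomy is trivial along every loop whose homology class is torsion.
\end{rem}

\begin{lemma}\label{NoBubble} For every $v>0$ there is a constant $C$ with the following property. Let $D$ be admissible, $p\in D$ and $t\leq1$. If the ball of radius $t$ about $p$ is disjoint from $K$ and has volume at least $vt^4$, then $|\Rm|\leq Ct^{-2}$ on the ball of radius $t/2$ about $p$.
\end{lemma}

\begin{proof} Otherwise, point selection and volume comparison give a rescaled limit $N$ which is a complete, non-flat, Ricci-flat K\"ahler surface with Euclidean volume growth. Its relatively compact open subsets embed in $X\setminus K$ by maps which almost preserve the complex structures. They therefore have trivial intersection form and trivial canonical bundle. By Theorem \ref{Compact} (2) and Remark \ref{Holonomy}, $N$ is ALE and hyperk\"ahler. This contradicts Theorem \ref{Instantons} (2).
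\end{proof}

\section{Ricci-flat Surfaces with Polyhedral Symmetry}

\subsection{An identity for the heat kernel}

Let $N$ be a complete hyperk\"ahler $4$-manifold. We denote its heat kernel by $h(t,p,q)$, its heat semigroup by $P_t$, and the volume of the ball of radius $t$ about $p$ by $V(p,t)$. By Li and Yau \cite{LY},
\begin{equation}\label{LiYau}
\frac{c\,e^{-Cd(p,q)^2/t}}{V(p,\sqrt t)}\leq h(t,p,q)\leq\frac{C\,e^{-c\,d(p,q)^2/t}}{V(p,\sqrt t)},
\end{equation}
and $h(t,p,p)\geq(4\pi t)^{-2}$ by \cite{ChY}. The manifold is \emph{non-parabolic} if the Green function $G=\int_0^\infty h\,dt$ is finite off the diagonal, and \emph{parabolic} otherwise. In the first case
\begin{equation}\label{Green}
c\,F(p,d(p,q))\leq G(p,q)\leq C\,F(p,d(p,q)),\qquad F(p,d):=\int_d^\infty\frac{t\,dt}{V(p,t)}.
\end{equation}

Let $I_0=1,I_1,I_2,I_3$ be the parallel quaternionic units, and let $\gamma$ be an isometry which commutes with them. Denoting the heat kernel on $1$-forms by $k$, we put
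\[
f_\gamma(t,p)=h(t,p,\gamma p),\qquad k_\gamma(t,p)=\tr\big(k(t,p,\gamma p)\circ\gamma_*\big).
\]
Since $\Ric=0$, the Hodge Laplacian on $1$-forms is the rough Laplacian. Kato's inequality therefore gives $|k_\gamma|\leq4f_\gamma$. The next lemma expresses the well-known relation between the spectra on functions and on $1$-forms of a hyperk\"ahler $4$-manifold (cf.\ \cite{HP}).

\begin{lemma}\label{Identity} We have $2\Delta f_\gamma=\partial_t(4f_\gamma-k_\gamma)$.
\end{lemma}

\begin{proof} On $1$-forms the Hodge Laplacian equals $dd^*+2d^*d^+$. The components of $d^+\alpha$ along the three K\"ahler forms are, up to sign, the functions $d^*I_a^{-1}\alpha$. So the Hodge Laplacian is $\sum_{a=0}^3I_add^*I_a^{-1}$, and
\[
-\partial_tk=\sum_{a=0}^3I_a\,(d_pd_qh)\,I_a^{-1}.
\]
We compose with $\gamma_*$ and take traces. This gives $-\partial_tk_\gamma=4\beta$, where $\beta=\sum_i(d_pd_qh)(e_i,\gamma_*e_i)$ for an orthonormal basis $(e_i)$. On the other hand, $\Delta f_\gamma=2\partial_tf_\gamma+2\beta$.
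\end{proof}

For $\gamma=1$ the standard heat coefficients \cite{Gi} give, as $t\to0$,
\[
f_1=(4\pi t)^{-2}+O(1),\qquad4f_1-k_1\to e:=\frac{|\Rm|^2}{192\pi^2}.
\]
For $0<T\leq\infty$ we let
\[
m_T(p)=\int_0^T\big(h(t,p,p)-(4\pi t)^{-2}\big)\,dt\geq0.
\]

\begin{lemma}\label{Energy} If $N$ is non-parabolic, then $\int_0^\infty P_te(p)\,dt\leq2m_\infty(p)$ for all $p$. If $N$ is parabolic, then $\int_Ne<\infty$.
\end{lemma}

\begin{proof} Integrating Lemma \ref{Identity} over $[0,T]$ gives $e\leq-2\Delta m_T+8f_1(T,\cdot)$. We apply the Dirichlet heat semigroups of an exhaustion of $N$ and integrate in time. Since $m_T\geq0$, we obtain
\[
\int_0^TP_te(p)\,dt\leq2m_T(p)+8\int_0^TP_t\big(f_1(T,\cdot)\big)(p)\,dt.
\]
By \eqref{LiYau} and volume comparison, $f_1(T,q)\leq C(1+d(p,q)/\sqrt T)^4f_1(T,p)$. Using \eqref{LiYau} again, we get
\begin{equation}\label{EnergyIneq}
\int_0^TP_te(p)\,dt\leq2m_T(p)+CT\,h(T,p,p).
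\end{equation}
The function $h(t,p,p)$ decreases in $t$. In the non-parabolic case it is integrable at infinity, so the last term tends to $0$. This proves the first assertion.

In the parabolic case $H(T)=\int_1^Th(t,p,p)\,dt$ tends to infinity, and the right side of \eqref{EnergyIneq} is at most $C(1+H(T))$. Let $U$ be the ball of radius $L\geq1$ about $p$. For $q\in U$ and $t\geq L^2$ we have $h(t,p,q)\geq c\,h(t,p,p)$, with $c$ independent of $L$. Hence
\[
c\,\big(H(T)-H(L^2)\big)\int_Ue\leq C(1+H(T)).
\]
Now let $T\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{The rigidity theorem}

\begin{thm}\label{Rigid} Let $M$ be a complete non-compact Ricci-flat K\"ahler surface. Assume that the binary tetrahedral group $\mathbb T$ acts on $M$ by holomorphic isometries, fixing a point $o$ and freely elsewhere. Assume also that every relatively compact open subset of $M$ has trivial intersection form and topologically trivial canonical bundle. Then $M$ is the flat space $\C^2$.
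\end{thm}

\begin{proof} The only two-dimensional complex representation of $\mathbb T$ which is free off the origin is the standard one in $SU(2)$. So this is the representation on $T_oM$. It is irreducible over $\R$. The curvature at $o$ is a trace-free symmetric endomorphism of $\Lambda^-_o\cong\mathfrak{su}(2)$, on which $\mathbb T$ acts irreducibly. Thus $\Rm(o)=0$.

Suppose first that $M=\R^4/\Lambda$ is flat, with $o$ the image of the origin. Then $\mathbb T$ normalizes $\Lambda$. If $\Lambda$ contains $v\mapsto Lv+b$, it contains the conjugate $v\mapsto Lv-b$, and hence the translation by $2b$. The translations in $\Lambda$ span a $\mathbb T$-invariant subspace. This subspace is proper because $M$ is not compact, so it is zero. Thus $\Lambda$ fixes the origin and is trivial.

From now on we assume that $M$ is not flat, and we derive a contradiction. The holonomy character $\pi_1(M,o)\to U(1)$ of the canonical bundle is $\mathbb T$-invariant. Let $\Pi$ be its image, and let $N\to M$ be the corresponding covering. Then $N$ is hyperk\"ahler. The action of $\mathbb T$ lifts to $N$ so that it fixes a point $\hat o$ over $o$. The lifted action commutes with $\Pi$ and with $I_1,I_2,I_3$. The fixed set of every $\gamma\neq1$ in $\mathbb T$ is $\Pi\hat o$.

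\medskip
\noindent\textbf{Case 1: $N$ is non-parabolic.} Put $m=m_\infty(\hat o)$. By Lemma \ref{Energy} we have $m>0$. For $\gamma\neq1$ in $\mathbb T$ let
\[
u_\gamma(p)=G(p,\gamma p).
\]
Integrating Lemma \ref{Identity} over $(0,\infty)$ shows that $u_\gamma$ is harmonic outside $\Pi\hat o$.

We compute its expansion at $\hat o$. Since $\Ric=0$, the first two coefficients in the short-time expansion of $h(t,p,q)$ are $1+O(d^3)$ and $O(d)$, where $d=d(p,q)$. Hence $h-(4\pi t)^{-2}e^{-d^2/4t}=O(t^{-1/2})$ near $\hat o$. Dominated convergence yields
\[
G(p,q)=\frac1{4\pi^2d(p,q)^2}+m+o(1)\qquad(p,q\to\hat o).
\]
In normal coordinates $v$ at $\hat o$ the map $\gamma$ is linear, and $|v-\gamma v|^2=\delta_\gamma|v|^2$ with $\delta_\gamma=2-\tr_\C\gamma$. The metric is Euclidean up to $O(|v|^3)$, because $\Rm(\hat o)=0$. Therefore
\[
u_\gamma=\frac1{4\pi^2\delta_\gamma|v|^2}+m+o(1),
\]
and the same holds at every point of $\Pi\hat o$.

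Thus $u_\gamma$ is positive and superharmonic. Non-negative harmonic functions on $N$ are constant \cite{CY1}, so its Riesz decomposition reads
\[
u_\gamma=\frac1{\delta_\gamma}\sum_{a\in\Pi}G(\cdot,a\hat o)+c_\gamma,\qquad c_\gamma\geq0.
\]
Comparing the constant terms at $\hat o$, we find
\[
c_\gamma=m-\frac{m+S}{\delta_\gamma},\qquad S:=\sum_{a\neq1}G(\hat o,a\hat o).
\]

Let $\gamma$ have order $6$. Then $\delta_\gamma=1$, so $S=c_\gamma=0$ and $u_\gamma=G(\cdot,\hat o)$. In particular $\inf u_\gamma=0$. On the other hand, $\delta_{\gamma^2}=3$ and $\delta_{\gamma^3}=4$ give
\[
u_{\gamma^2}\geq2m/3,\qquad u_{\gamma^3}\geq3m/4.
\]
We have $d(p,\gamma p)\leq d(p,\gamma^2p)+d(p,\gamma^3p)$, and $F(p,2d)\geq F(p,d)/4$ by volume comparison. So \eqref{Green} implies $u_\gamma\geq c\min(u_{\gamma^2},u_{\gamma^3})$. This is bounded away from zero, a contradiction.

\medskip
\noindent\textbf{Case 2: $N$ is parabolic.} Since $e\not\equiv0$, the integral $\int_0^\infty P_te\,dt$ diverges on $N$. It has the same value on the universal covering. By Lemma \ref{Energy}, the universal covering is therefore parabolic and has finite total energy. Hence $\pi_1(M)$ is finite, and $N=M$ by Remark \ref{Holonomy}.

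Now Theorem \ref{Instantons} applies. The types ALE and ALF are non-parabolic. So $M$ is the interior of a compact manifold whose boundary $\Sigma$ is connected and satisfies $1\leq b_1(\Sigma)\leq3$. We have $b_1(M)=b_3(M)=0$. The map $H^2_c(M,\R)\to H^2(M,\R)$ vanishes because the intersection form is trivial. The exact sequence of the pair gives $b_2(M)=b_1(\Sigma)$, and thus $\chi(M)\in\{2,3,4\}$.

However, the quaternion subgroup of $\mathbb T$ acts freely on $M\setminus\{o\}$. Hence $\chi(M)\equiv1\pmod8$, again a contradiction.
\end{proof}

\section{Necks in K\"ahler--Einstein Domains}

\subsection{Necks and non-collapsing}

\begin{df} Let $D\supset K$ be admissible and let $0<\kappa\leq\varepsilon<1/10$. An \emph{$(\varepsilon,\kappa)$-neck of size} $s\leq1$ in $D$ is a smooth embedding $\iota$ of the annulus $\{\varepsilon\leq r\leq1\}\subset\cone$ into $D\setminus K$ such that:
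\begin{itemize}
\item[(i)] $e^{-\kappa}g_\cone\leq s^{-2}\iota^*g_D\leq e^\kappa g_\cone$;
\item[(ii)] on the side away from the annulus, $\iota(\{r=\varepsilon\})$ bounds a compact domain of $D$ which contains $K$. We call it the \emph{inner domain}.
\end{itemize}
If $\kappa=\varepsilon$ we speak of an \emph{$\varepsilon$-neck}.
\end{df}

\begin{lemma}\label{Local} If $\varepsilon$ is sufficiently small, the inner domain of an $\varepsilon$-neck of size $s$ has diameter at most $3\varepsilon s$. Moreover, the harmonic radius of $g_D$ is at least $c\varepsilon s$ at every point of the neck.
\end{lemma}

\begin{proof} At the points with $r\geq2\varepsilon$, the second assertion follows from Lemma \ref{NoBubble} with $t=\varepsilon s/2$.

For the rest, consider a sequence of necks with $\varepsilon\to0$, and divide all distances by $\varepsilon s$. By Theorem \ref{Compact}, a subsequence converges to a Ricci-flat orbifold $Y$ which contains $\{r>1\}\subset\cone$ as an open subset. By analyticity $Y$ is flat, so it is a quotient of $\R^4$. The preimage of $\{r=2\}$ in $\R^4$ is a disjoint union of round spheres of radius $2$. The inner side of $\{r=2\}$ is therefore the quotient of a ball by a group acting freely on its boundary. Hence $Y=\cone$. The convergence is smooth away from the vertex, and both assertions follow.
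\end{proof}

Let $v_\Gamma$ be the volume of the unit ball about the vertex of $\cone$.

\begin{lemma}\label{Limit} Let $D_j\supset K$ be admissible domains, and let $t_j\to0$. Assume that, with respect to $g_{D_j}$,
\[
\diam(K)/t_j\to0\qquad\text{and}\qquad\Vol B(t_j)\geq\tfrac23v_\Gamma t_j^4.
\]
Then a subsequence of $(D_j,t_j^{-2}g_{D_j},o)$ converges to $(\cone,g_\cone,0)$, smoothly away from the vertex.
\end{lemma}

\begin{proof} Let $(Y,o)$ be an orbifold limit. It is not compact. It is smooth outside $o$ by Lemma \ref{NoBubble}. Let $\Gamma_o$ be its local group at $o$. Volume comparison gives $|\Gamma_o|\leq\frac32|\Gamma|$.

Relatively compact open subsets of $Y\setminus\{o\}$ embed in $X\setminus K\cong(S^3/\Gamma)\times\R$ for large $j$. We pull back the universal covering of $X\setminus K$. After passing to a diagonal subsequence, we obtain a Galois covering of $Y\setminus\{o\}$ with group $\Gamma$.

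The image of a small sphere $S^3/\Gamma_o$ about $o$ separates the two ends of $X\setminus K$. It thus projects to $S^3/\Gamma$ with degree $\pm1$, and the induced map $\Gamma_o\to\Gamma$ is surjective. By the bound on $|\Gamma_o|$ it is an isomorphism.

Hence $Y=M/\Gamma$, where $M$ is a smooth complete Ricci-flat K\"ahler surface on which $\Gamma$ acts freely outside one fixed point. Away from that point, relatively compact open subsets of $M$ embed almost holomorphically in the universal covering $S^3\times\R$ of $X\setminus K$. So the topological hypotheses of Theorem \ref{Rigid} hold. Since $\Gamma\supset\mathbb T$, we get $M=\C^2$ and $Y=\cone$.
\end{proof}

\begin{prop}\label{NonCollapse} There is an $\varepsilon>0$ with the following property. Suppose that $D_j$ has an $\varepsilon$-neck of size $s_j$, that $t_j\to0$ and that $s_j/t_j\to0$. Then the conclusion of Lemma \ref{Limit} holds.
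\end{prop}

\begin{proof} By Lemmas \ref{Local} and \ref{Limit}, it suffices to find $\varepsilon,t_0>0$ such that an $\varepsilon$-neck of size $s$ forces $\Vol B(t)\geq\frac23v_\Gamma t^4$ for $s\leq t\leq t_0$. For small $\varepsilon$ the strict inequality holds at $t=s$.

If no such constants exist, there are $\varepsilon_j$-necks of size $s_j$ with $\varepsilon_j\to0$, and radii $t_j\geq s_j$ with $t_j\to0$ at which equality holds. Then $\diam(K)/t_j\leq3\varepsilon_j$, so Lemma \ref{Limit} applies. It gives $t_j^{-4}\Vol B(t_j)\to v_\Gamma$ along a subsequence, a contradiction.
\end{proof}

\noindent\textbf{Notation:} We fix this $\varepsilon$ for the rest of the article. The constants below do not depend on $D$.

\subsection{Persistence of necks}

The next proof uses the construction of peak sections due to Tian \cite{Ti} and to Donaldson and Sun \cite{DS}.

\begin{lemma}\label{Potential} There are $t_*,s_*,C>0$ such that, if $D$ has an $\varepsilon$-neck of size at most $s_*$, then $\omega_D=\ddb\psi$ on $B(t_*)$ for a function $\psi$ with $|\psi|\leq C$.
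\end{lemma}

\begin{proof} Take integers $l_j\to\infty$ and domains $D_j$ with $\varepsilon$-necks of size $s_j=o(l_j^{-1/2})$. It suffices to find, along a subsequence, uniformly bounded potentials on $B(l_j^{-1/2})$.

The metric $l_j\omega_{D_j}$ is the curvature form of the $l_j$-th power of the canonical bundle. By Proposition \ref{NonCollapse} we may assume that it converges to the flat metric of $\cone$. On annuli, these bundles with their connections subconverge to a bundle whose curvature is the flat K\"ahler form. Such a bundle is unique up to a character of $\Gamma$. Its $|\Gamma|$-th power therefore has a holomorphic section $\sigma$ with $|\sigma|^2=e^{-cr^2}$.

There are cut-off functions $\chi$ with compact support in $\cone\setminus\{0\}$, equal to $1$ on $\{1\leq r\leq3\}$, for which $\|\sigma\,\bar\partial\chi\|_{L^2}$ is arbitrarily small. We transplant $\chi\sigma$ to $D_j$ and correct it by H\"ormander's estimate. This gives holomorphic pluricanonical forms $\sigma_j$ of degree $l_j|\Gamma|$. They have bounded $L^2$-norms in the rescaled metrics, and $|\sigma_j|\geq c$ along the hypersurface $\{r=2\}$.

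Inside this hypersurface $\sigma_j$ has no zeros, since $X$ contains no compact curve. We put $\psi=-(l_j|\Gamma|)^{-1}\log|\sigma_j|^2$ there, so that $\ddb\psi=\omega_{D_j}$. The maximum principle bounds $\psi$ from above. In the rescaled metric $\Delta|\sigma_j|\geq-C|\sigma_j|$, so the mean value inequality bounds $|\sigma_j|$ from above. This bounds $\psi$ from below.
\end{proof}

\begin{lemma}\label{Harnack} After decreasing $s_*$, the following holds. Let $D$ have an $\varepsilon$-neck of size $s\leq s_*$. Let $u>0$ satisfy $\tr_{\omega_D}\ddb u=u$ on $D$ and $u(o)=1$. Then
\[
\big|\ddb u-\tfrac12\omega_D\big|_{\omega_D}\leq Cs^{1/2}\quad\text{on the neck}.
\]
\end{lemma}

\begin{proof} \textbf{Claim:} There are $\theta\in(0,1/2)$, $L\geq10$ and $t_0,C>0$ such that
\[
\osc_{B(\theta t)}w\leq\theta^3\osc_{B(t)}w+Ct^2\sup_{B(t)}|\Delta w|
\]
for all $Ls\leq t\leq t_0$ and all smooth functions $w$ on $B(t)$.

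A $\Gamma$-invariant harmonic function on the unit ball of $\R^4$ has no Taylor terms of degree $1$, $2$ or $3$. Indeed, $-1\in\Gamma$, and $\R^4$ is irreducible. Its oscillation on the ball of radius $\theta$ is thus at most $C_0\theta^4$ times its total oscillation. We fix $\theta$ with $C_0\theta<1$.

If the claim fails, there is a sequence of counterexamples with $L,C\to\infty$ and $t_0\to0$. We normalize them by $w(o)=0$ and $\osc_{B(t)}w=1$. Then $t^2\sup|\Delta w|\to0$. After rescaling, the functions are locally equicontinuous because of the lower Ricci bound. By Proposition \ref{NonCollapse} they subconverge to a bounded function on the unit ball of $\cone$ which is harmonic outside the vertex. It lifts to a $\Gamma$-invariant harmonic function whose oscillation on the ball of radius $\theta$ is at least $\theta^3$. This contradicts the choice of $\theta$ and proves the claim.

We apply the claim to $w=u-\psi/2$, where $\psi$ comes from Lemma \ref{Potential}. The gradient estimate \cite{CY1} gives $|\nabla\log u|\leq C$. So $w$ is bounded on $B(t_*)$, and $\Delta w=2(u-1)$ is Lipschitz there and vanishes at $o$. The last term in the claim is then at most $Ct^3$. Iteration gives
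\[
\osc_{B(Ls)}w\leq Cs^{5/2}.
\]
By Lemma \ref{Local} we can apply the Schauder estimate on balls of radius $c\varepsilon s$ about the points of the neck. It yields $|\nabla^2w|\leq Cs^{1/2}$.
\end{proof}

\begin{prop}\label{Persist} There is an $s_{**}>0$ with the following property. Let $D_t$, $t\in[a,a']$, be an increasing family of admissible domains as in Lemma \ref{Family}, and put $\tau_t=-\varphi_{D_t}(o)$. If $\iota$ is an $(\varepsilon,\varepsilon/2)$-neck of size $s\leq s_{**}$ in $D_a$, then for every $t$ it is an $\varepsilon$-neck in $D_t$ of size
\[
s_t=s\,e^{-(\tau_t-\tau_a)/4}.
\]
\end{prop}

\begin{proof} We write $\varphi_t$ and $\omega_t$ for the solutions on $D_t$. The function $\tau_t$ is continuous and non-decreasing. Let $[a,b]$ be the largest interval on which the assertion holds.

For $t<t'$ in $[a,b]$ put $\eta=\tau_{t'}-\tau_t$. The non-negative function $\varphi_t-\varphi_{t'}$ solves the linear equation
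\[
\int_0^1\tr_{\lambda\omega_t+(1-\lambda)\omega_{t'}}(\ddb u)\,d\lambda=u.
\]
If $\eta=0$, it vanishes by the strong maximum principle. Otherwise we let $u=(\varphi_t-\varphi_{t'})/\eta$.

Suppose that $t$ and $t'$ tend to a common value. By Lemma \ref{Family} the coefficients of the equation converge smoothly on compact sets. By the Harnack and Schauder estimates, $u$ subconverges smoothly to a function as in Lemma \ref{Harnack}. Since $[a,b]$ is compact, it follows that on the neck
\[
\big|\ddb u-\tfrac12\omega_t\big|_{\omega_t}\leq2Cs_t^{1/2}
\]
whenever $t'-t$ is sufficiently small. As $\omega_{t'}=\omega_t-\eta\,\ddb u$, we obtain
\[
\big|e^{\eta/2}\omega_{t'}-\omega_t\big|_{\omega_t}\leq2Cs_t^{1/2}\eta+O(\eta^2).
\]

We multiply these estimates along finer and finer partitions. On the neck, $s_t^{-2}\omega_t$ and $s^{-2}\omega_a$ then differ by a factor of at most
\[
\exp\Big(2Cs^{1/2}\int_0^\infty e^{-\tau/8}\,d\tau\Big)=\exp\big(16Cs^{1/2}\big).
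\]
For small $s_{**}$ this is at most $e^{\varepsilon/4}$. So $\iota$ is an $(\varepsilon,3\varepsilon/4)$-neck in $D_b$, and continuity forces $b=a'$.
\end{proof}

\section{Biholomorphic Maps between Exceptional Surfaces}

We can now recover the function $r$, up to a bounded factor, from the complex manifold $X$.

\begin{prop}\label{Radius} There are $C,R_0>0$ with the following property. For every point $p$ with $r(p)\geq R_0$ there is a compact set $K_p\subset X$ such that
\[
C^{-1}r(p)\leq e^{-\varphi_D(o)/4}\,d_D(o,p)\leq C\,r(p)
\]
whenever $D\supset K_p$ is a component of a sublevel set of any smooth strictly plurisubharmonic exhaustion.
\end{prop}

\begin{proof} Let $D(R)=\{\varrho<R^2\}$ and $\varphi_R=\varphi_{D(R)}$. For $\lambda>0$, let $\Phi_\lambda$ be the potential of the complex hyperbolic solution of \eqref{KE} on $\{r<\lambda\}\subset\cone$.

\textbf{Claim:} After the dilation by $1/R$, the functions $\varphi_R+4\log R$ converge to $\Phi_1$, smoothly on compact subsets of $\{0<r<1\}$.

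By \eqref{Rho}, the constant in \eqref{Barrier} does not depend on $R$. Hence
\[
\varphi_R+4\log R\geq-2\log(1-\varrho/R^2)-C.
\]
The interior estimates in the proof of Lemma \ref{Family} are uniform in the rescaled coordinates. So there are subsequential limits $\Phi$ on $\{0<r<1\}$. Each of them solves \eqref{KE} and tends to $+\infty$ as $r\to1$. Near the vertex it is bounded below, and it is bounded above by the maximum principle for $\varphi_R$.

Let $\delta>0$ and $\lambda<1<\lambda'$. The functions
\[
\Phi-\Phi_\lambda+\delta\log r\qquad\text{and}\qquad\Phi_{\lambda'}-\Phi+\delta\log r
\]
attain their maxima at interior points other than the vertex. Since $\log r$ is negative and plurisubharmonic, \eqref{KE} shows that these maxima are non-positive. Letting $\delta\to0$ and $\lambda,\lambda'\to1$ gives $\Phi=\Phi_1$. This proves the claim.

The metric of $\Phi_1$ is $c_0^2g_\cone(1+O(r^2))$ for some $c_0>0$. Fix a sufficiently small $b>0$. For all large $R$, the annulus $\{\varepsilon bR\leq r\leq bR\}$ is then an $(\varepsilon,\varepsilon/2)$-neck of size $c_0b\leq s_{**}$ in $D(R)$.

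The function $\varphi_R+4\log R$ is bounded on this neck, uniformly in $R$. With $\psi$ from Lemma \ref{Potential}, the difference $\varphi_R-\psi$ is pluriharmonic on the inner domain. Therefore
\[
\varphi_R(o)=-4\log R+O(1).
\]

Given $p$, we take $R=r(p)/b$ and $K_p=\overline{D(R)}$. Let $D_t$ be the component of $D\cap\{\varrho<t\}$ containing $o$. As $t$ increases from $R^2$, this family passes from $D(R)$ to $D$. By Proposition \ref{Persist}, our annulus is an $\varepsilon$-neck in $D$ whose size $s$ is comparable to $R\,e^{\varphi_D(o)/4}$. The point $p$ lies on its outer boundary, and $o$ lies in its inner domain. So $s/2\leq d_D(o,p)\leq2s$ by Lemma \ref{Local}.
\end{proof}

\begin{thm}\label{Main} Let $X$ and $X'$ be smooth surfaces of the form \eqref{Normal}. Then every biholomorphic map $\Psi\colon X\to X'$ has the form $(x,y,z)\mapsto(\alpha x,\beta y,\zeta z)$ with $\alpha,\beta,\zeta\in\C^*$.
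\end{thm}

\begin{proof} The surfaces have the same type, since $b_2=n$ in type $E_n$. We take $\Psi(o)$ as the base point of $X'$ and mark the objects attached to $X'$ by a prime.

Let $p\in X$ lie outside a sufficiently large compact set. Choose a sublevel set $D'$ of $\varrho'$ which contains $\Psi(K_p)$ and $K'_{\Psi(p)}$, and put $D=\Psi^{-1}(D')$. By uniqueness, $\Psi$ is an isometry from $g_D$ to $g_{D'}$. The difference
\[
\varphi_D(o)-\varphi_{D'}(\Psi(o))=\log\frac{\Psi^*\mu'}{\mu}(o)
\]
does not depend on $D$. Applying Proposition \ref{Radius} to both surfaces, we obtain
\[
C^{-1}r(p)\leq r'(\Psi(p))\leq C\,r(p).
\]

A holomorphic function of polynomial growth on $X$ is regular. Represent it by a polynomial of minimal weighted degree $w$. The leading part of this polynomial does not vanish identically on $\cone$, so the function grows exactly like $r^w$. Thus $\Psi$ is algebraic, and $\Psi^*$ is an isomorphism of the coordinate rings filtered by weighted degree. The weights show that
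\[
\Psi(x,y,z)=\big(\alpha x+c_1,\ \beta y+c_2x+c_3,\ \zeta z+Q(x,y)\big),\qquad\alpha\beta\zeta\neq0,
\]
where the weighted degree of $Q$ does not exceed that of $z$.

By degrees, this substitution turns the equation of $X'$ into a constant multiple of the equation of $X$. The terms linear in $z$ give $Q=0$. The terms with $y^2$ then give $c_2=c_3=0$. Finally, $c_1=0$ follows from the coefficient of $x^3$, $x^2y$ or $x^4$ in the types $E_6$, $E_7$ and $E_8$, respectively.
\end{proof}

The weights define an action of $\C^*$ on the space $\C^n$ of coefficients $(a_i,b_j)$, and all weights of this action are positive.

\begin{cor}\label{Cor} Two surfaces of type $E_n$ are biholomorphic if and only if their coefficient vectors lie in the same $\C^*$-orbit. The holomorphic automorphism group of such a surface is finite. For general coefficients it is generated by $z\mapsto-z$.
\end{cor}

\begin{proof} A diagonal map as in Theorem \ref{Main} preserves the leading part of the equation up to a constant. Hence it is a weighted dilation, possibly composed with $z\mapsto-z$. The coefficient vector of a smooth surface is non-zero, so its stabilizer in $\C^*$ is finite. A dilation which fixes a vector without zero entries acts trivially on $x$ and $y$.
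\end{proof}

\begin{rem}\label{Sharp} A surface of type $A$ has the form $xy=P(z)$ and admits the transcendental automorphism $(e^zx,e^{-z}y,z)$. A surface of type $D$ has the form $z^2=xy^2+2cy+P(x)$. It carries the complete vector field $z\partial_y+(xy+c)\partial_z$, whose time-one map is transcendental. So algebraicity fails in all the remaining types. Our proof breaks down at Theorem \ref{Rigid}: the Taub--NUT metric on $\C^2$ is invariant under the cyclic and the binary dihedral groups.
\end{rem}

\begin{ex} The holomorphic automorphism group of the Brieskorn surface $z^2=y^3+x^5+1$ is cyclic of order $30$. It consists of the maps $(\alpha x,\beta y,\zeta z)$ with $\alpha^5=\beta^3=\zeta^2=1$. Two smooth members of the family
\[
z^2=y^3+ty+x^5+1,
\]
with parameters $t$ and $t'$, are biholomorphic if and only if $t^3=t'^3$.
\end{ex}

\end{document}
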